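\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Avg}{\mathop{\mathbb{E}}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\crk}{r_{2^\infty}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcG}{\mathcal{G}}

\title{\textbf{Rank zero quadratic twists by shifted primes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/\Q$ be an elliptic curve with full rational $2$-torsion and no rational cyclic subgroup of order $4$, and let $h$ be a nonzero integer. We prove that, unless the root number forbids it, a positive proportion of primes $p$ are such that $p+h$ is squarefree and the twist of $E$ by $p+h$ has rank zero. The result is uniform in $h$. In particular, every sufficiently large integer is the sum of a prime and a squarefree non-congruent number.

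The main new ingredient is cancellation in sums of Cassels--Tate pairings over arithmetic progressions whose modulus is a power of the length. For twists with many large prime factors, the exponent we can allow is inversely proportional to the depth of the descent. This lets us run a higher $2$-descent against an upper bound sieve for the primes.
\end{abstract}

\section{Introduction}
\subsection{Ranks in quadratic twist families}
Given an elliptic curve $E:y^2=f(x)$ over $\Q$ and a squarefree integer $n$, write $E^n$ for the twist $ny^2=f(x)$. Let $w(E^n)$ be its root number and let $\crk(E^n)$ be the corank of its $2^\infty$-Selmer group. This corank is an upper bound for the Mordell--Weil rank, and Monsky \cite{Monsky} showed that
\begin{equation}\label{eq:parity}
(-1)^{\crk(E^n)}=w(E^n).
\end{equation}
Goldfeld's conjecture \cite{Goldfeld} predicts that the rank is almost always as small as the root number allows. Its weak form asks only that ranks $0$ and $1$ each occur a positive proportion of the time.

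Throughout this paper, $N$ is the conductor of $E$, and we assume that
\begin{equation}\label{eq:hyp}
E[2]\subseteq E(\Q),\ \text{ and $E$ has no cyclic subgroup of order $4$ defined over $\Q$.}
\end{equation}
The congruent number curve $y^2=x^3-x$ is an example. For such curves, Heath-Brown \cite{HB1,HB2}, Swinnerton-Dyer \cite{SD} and Kane \cite{Kane} found the distribution of $\Sel_2E^n$. Smith \cite{Smi17} then proved that $\crk(E^n)\le1$ for almost all $n$, and later removed the assumption \eqref{eq:hyp} \cite{Smi22,Smi25}.

Much less is known when $n$ is confined to a set of density zero. For twists by primes there is a conjecture of Silverman; see \cite{KL}. For twists by polynomial values, Koymans--Pagano--Sofos \cite{KPS} used a sieve to bound the moments of $\#\Sel_2E^n$, and Koymans--Smith \cite{KS26} extended this to very general families. Such arguments lose a constant factor. They show that the rank is usually bounded, but they do not show that it is ever zero.

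\subsection{Our results}
We consider twists by the shifted primes $p+h$. The group $\Sel_2E^{p+h}$ depends on the Legendre symbols between all prime factors of $p+h$, including those too large to be seen by the distribution of primes in progressions. To our knowledge, it was not known that $p+1$ is a squarefree non-congruent number for infinitely many $p$. We prove the weak Goldfeld conjecture for Selmer coranks in this family.

\begin{theorem}\label{thm:shift}
Suppose that $E$ satisfies \eqref{eq:hyp}. Let $h\ne0$ be an integer and let $r\in\{0,1\}$. Suppose that there is a squarefree $n>0$ with $w(E^n)=(-1)^r$ and $\gcd(n-h,2N)=1$. Then
\[
\liminf_{X\to\infty}\frac{\#\{p\le X:\ p+h\text{ is squarefree and }\crk(E^{p+h})=r\}}{\pi(X)}>0.
\]
\end{theorem}

The existence of $n$ is necessary by \eqref{eq:parity}. For $r=0$, the twists counted here have Mordell--Weil rank zero.

The proof balances a loss against a gain. Replacing the primes by a Selberg sieve of level $X^\theta$ loses a factor of about $1/\theta$. Each step of a higher descent halves the proportion of twists that could have corank at least $2$. So it is enough to carry out $k$ steps in progressions of modulus up to $X^\theta$, with $\theta$ much larger than $2^{-k}$. We reach $\theta\gg1/k$ for twists that have about $32k$ prime factors of size $X^{\asymp1/k}$. A positive proportion of shifted primes have this shape.

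For each step, we write the Cassels--Tate pairing in terms of Milnor invariants of primes, in the sense of Morishita \cite{Morishita}, using Koch's presentation of the maximal pro-$2$ Galois group of $\Q$ \cite{Koch}. The Cauchy--Schwarz inequality removes every invariant but one, and we apply it while keeping the large primes in fixed residue classes. The surviving invariant is then described by a Frobenius element in one of Smith's governing fields \cite{Smi17}. Trilinear sums of R\'edei symbols, which correspond to the first step, were studied in \cite{KS24}. Our governing fields form a sparse set and have large discriminants, so we handle them with the Chebotarev theorem for families of Lemke Oliver--Smith \cite{LOS}.

\begin{remark}
We do not prove that $\crk(E^{p+h})\le1$ for almost all $p$. A typical integer up to $X$ has only about $\log(1/\theta)$ prime factors above $X^\theta$, which is too few for our argument.
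\end{remark}

\subsection{Other applications}
Our estimates hold uniformly for $|h|\le X$, so they also apply to a problem of Goldbach type.

\begin{theorem}\label{thm:goldbach}
Let $E$ be the curve $y^2=x^3-x$ and let $r\in\{0,1\}$. Every sufficiently large integer $h$ has $\gg h/\log h$ representations $h=p+n$ with $p$ prime, $n>0$ squarefree and $\crk(E^n)=r$. In particular, $h$ is the sum of a prime and a squarefree non-congruent number.
\end{theorem}

We can also treat several curves at once.

\begin{theorem}\label{thm:several}
Let $E_1,\dots,E_s$ satisfy \eqref{eq:hyp}, with conductors $N_1,\dots,N_s$. Let $h\neq0$, and let $n>0$ be squarefree with $\gcd(n-h,2N_1\cdots N_s)=1$. Then, for a set of primes $p$ of positive lower density, $p+h$ is squarefree and
\[
\crk(E_i^{p+h})=\tfrac12\big(1-w(E_i^n)\big)\quad\text{for all }i\le s.
\]
\end{theorem}

\begin{remark}
The preprint \cite{OAI} proves that, if an elliptic curve over $\Q$ with a rational point of order two has $\crk\le1$, then its analytic rank and its Mordell--Weil rank both equal $\crk$. See also \cite{BT} for corank zero. Given this result, the three theorems above hold for analytic and Mordell--Weil ranks, and every large integer is also the sum of a prime and a squarefree congruent number. Our proofs do not use it.
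\end{remark}

\subsection{Overview of the paper}
Section \ref{sec:marked} states our main technical result, Theorem \ref{thm:main}. Section \ref{sec:algebra} describes Selmer groups by cocycles on a free pro-$2$ group. In Section \ref{sec:two}, we show that most shifted primes of the shape we need have a small and nondegenerate $2$-Selmer group. In Section \ref{sec:sums}, we estimate sums of Cassels--Tate pairings in progressions and prove Theorem \ref{thm:main}. The theorems above are deduced in Section \ref{sec:apps}.

\section{Twists with many large prime factors}\label{sec:marked}

\begin{definition}
Fix a large integer $K$, and let $X$ be large in terms of $K$. Let $Y$ be the largest power of $2$ not exceeding $X^{1/(200K)}$, and put
\[
\ell=\log\log X,\qquad M=(\log2)^K\frac{X}{\log X}.
\]
A \emph{marked integer} is a tuple $(n,P_0,P_1,\dots,P_K)$, where $n>0$ is squarefree and the $P_i$ are distinct prime factors of $n$ with
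\[
X^{1/10}<P_0\le X^{1/5}\qquad\text{and}\qquad Y<P_1,\dots,P_K\le Y^2.
\]
For an integer $h$ with $0<|h|\le X$, let $\mcP(X,h)$ be the set of marked integers with $n\le X$ and $|n-h|$ prime.
\end{definition}

\begin{theorem}\label{thm:main}
Suppose that $E$ satisfies \eqref{eq:hyp}. There is $C>0$, depending only on $E$, with the following property. If $K\ge C$, if $X$ is large enough in terms of $E$ and $K$, and if $0<|h|\le X$, then at most $CM/\log K$ elements of $\mcP(X,h)$ satisfy $\crk(E^n)\ge2$.
\end{theorem}

Implied constants may depend on $E$. They depend on $K$ only when a subscript says so, and they never depend on $h$. The notation $o(\cdot)$ refers to $X\to\infty$ with $K$ fixed, uniformly in $h$. We will often use that $P_0\cdots P_K\le X^{1/4}$ and that
\begin{equation}\label{eq:mertens}
\sum_{P_0,\dots,P_K}\frac1{\varphi(P_0\cdots P_K)}=(\log2)^{K+1}+o(1).
\end{equation}
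This remains true if the $O_K(1)$ primes above $Y$ that divide $h$ are omitted.

The next lemma shows that the exceptional set in Theorem \ref{thm:main} is a small part of $\mcP(X,h)$.

\begin{lemma}\label{lem:lower}
Let $q$ be a positive even integer divisible by the square of each of its prime factors. Suppose that $\gcd(a,q)$ is squarefree and $\gcd(a-h,q)=1$. Then, for large $X$, there are $\gg_qM$ elements of $\mcP(X,h)$ with $n\equiv a\bmod q$.
\end{lemma}

\begin{proof}
Let $\Pi\gg X/\log X$ be the number of $n\le X$ with $|n-h|$ prime. Only $O(\log X)$ of these have a factor in common with $h$, and we ignore them. Fix a large constant $A$. We count tuples $(n,P_0,\dots,P_K)$ as in the lemma, but with squarefreeness weakened to the condition that $p^2\nmid n$ for all $p\le A$. By inclusion--exclusion, the Bombieri--Vinogradov theorem and \eqref{eq:mertens}, their number is
\[
(1+o(1))\,\frac{(\log2)^{K+1}\,\Pi}{\varphi(q)}\prod_{p\le A,\ p\nmid qh}\Big(1-\frac1{p(p-1)}\Big)\gg_qM,
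\]
with implied constant independent of $A$. By the Brun--Titchmarsh inequality, $O(M/A)$ of these tuples have $p^2\mid n$ for some $A<p\le(\log X)^2$. Trivially, $O_K(X/(\log X)^2)$ have $p^2\mid n$ for a larger $p$. Now take $A$ large in terms of $q$.
\end{proof}

\section{Selmer groups and cocycles on a free group}\label{sec:algebra}
\subsection{Generators}
Let $G$ and $G_v$ be the maximal pro-$2$ quotients of the absolute Galois groups of $\Q$ and $\Q_v$. For odd $p$, put $p^*=(-1)^{(p-1)/2}p$. Let
\[
\epsilon_{-1},\ \epsilon_2,\ \epsilon_p:\ G\to\{0,1\}
\]
be the functions recording whether $\sqrt{-1}$, $\sqrt2$, $\sqrt{p^*}$ is moved. Modulo $2$, they form a basis of $\Hom(G,\F_2)$.

\begin{definition}
For odd $p$, choose a generator $x_p$ of the inertia subgroup of $G_p$ and a Frobenius element $y_p$. The group $G_p$ is generated by these, subject to $y_px_py_p^{-1}=x_p^p$. In $G_2$, choose inertia elements $x_{-1},x_2$ dual to $\epsilon_{-1},\epsilon_2$, and a Frobenius element $y_2$. Let $y_\infty$ generate $G_\infty$. Let $F_v$ be the free pro-$2$ group on the elements chosen at $v$. The map $F_v\to G_v$ is surjective, and $\Hom(F_v,\F_2)=\Hom(G_v,\F_2)$.

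Choosing a place of $\overline\Q$ above each $v$ gives maps $G_v\to G$. The images of the $x_i$ are dual to the $\epsilon_i$, so they generate $G$. Let $F$ be the free pro-$2$ group on generators $x_i$ converging to $1$. Lift each $y_v$ to $F$, which gives maps $F_v\to F$ lying over $G_v\to G$. We call this collection of choices a \emph{frame}.
\end{definition}

The following is a form of Koch's presentation \cite{Koch}.

\begin{lemma}\label{lem:koch}
Let $\Phi:F\to\Gamma$ be a continuous homomorphism to a finite $2$-group. If the restriction of $\Phi$ to $F_p$ factors through $G_p$ for every prime $p$, then $\Phi$ factors through $G$.
\end{lemma}

\begin{proof}
Take a central subgroup $Z\subseteq\Gamma$ of order $2$. By induction on $\#\Gamma$, the map $F\to\Gamma/Z$ factors through $G$. The obstruction to lifting $G\to\Gamma/Z$ to $\Gamma$ lies in $\mathrm{Br}(\Q)[2]$. It vanishes at every finite place, so it vanishes. A lift agrees with $\Phi$ on all but finitely many $x_i$. After twisting by a quadratic character, it agrees with $\Phi$ on all of them.
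\end{proof}

The hypothesis at $p$ is automatic if $\Phi$ kills the inertia elements chosen at $p$, as the restriction then factors through the unramified quotient of $G_p$.

\subsection{Local conditions}
Let $T$ be the $2$-adic Tate module of $E$. Since $E[2]$ is rational, Galois acts through a map $\rho:G\to1+2\End(T)$. For squarefree $n>0$, let $\Sigma=\Sigma(n)$ be the set of primes dividing $n$ but not $2N$, and let $S$ consist of $-1$ and the primes dividing $2N$. Write $n=n_0\prod_{p\in\Sigma}p^*$. We identify $E^n[2^k]$ with $T/2^kT$ under the action
\[
\rho_n=\rho\,\chi_{n_0}\prod_{p\in\Sigma}(1-2\epsilon_p),
\]
where $\chi_{n_0}$ is the quadratic character attached to $n_0$.

A \emph{Kummer cocycle} modulo $2^k$ at $v$ is a cocycle $g\mapsto(g-1)P$ with $2^kP\in E^n(\Q_v)$. Let $Z_k(n)$ be the group of cocycles $G\to E^n[2^k]$ whose restriction to every $G_v$ is a Kummer cocycle. These are the cocycles representing classes in the $2^k$-Selmer group, and $Z_1(n)=\Sel_2E^n$.

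A \emph{labeling} is a tuple $\alpha=(\alpha_i)_{i\in S\cup\Sigma}$ of elements of $T$ or of a quotient of $T$. It determines a cocycle $\phi_\alpha$ on $F$, for the action $\rho_n$, which sends $x_i$ to $\alpha_i$ and vanishes on the other generators. For $p\in\Sigma$, put
\[
R_p(\alpha)=\phi_\alpha(y_p)-\tfrac12\big(1-\rho_n(y_p)\big)\alpha_p.
\]

\begin{lemma}\label{lem:local}
The group $Z_k(n)$ consists of the cocycles $\phi_\alpha\bmod2^k$ such that
\begin{enumerate}
\item[(1)] for each $v\mid2N\infty$, the restriction to $F_v$ is inflated from a Kummer cocycle, and
\item[(2)] for each $p\in\Sigma$, we have $R_p(\alpha)\equiv0\bmod2^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $p\nmid2Nn$, the Kummer cocycles are the cocycles that vanish on $x_p$. At $p\in\Sigma$, the element $x_p$ acts by $-1$, so $E^n(\Q_p)$ is the product of $E[2]$ and a uniquely $2$-divisible group. The Kummer cocycles at $p$ are therefore the maps $g\mapsto\frac12(1-\rho_n(g))t$ with $t\in T/2^kT$. This map sends $x_p$ to $t$, so (2) is the local condition at $p$. Finally, a cocycle on $F$ satisfying all the local conditions factors through $G$, by Lemma \ref{lem:koch} applied to $(\phi_\alpha,\rho_n)\bmod2^k$.
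\end{proof}

Define a homomorphism $\gamma:G\to\End(E[2])$ by $\gamma=\frac12(1-\rho\chi_{n_0})\bmod2$. It factors through $(\Z/8N\Z)^\times$. When $k=1$, condition (2) reads
\begin{equation}\label{eq:levelone}
\sum_{i\in S}\epsilon_i(y_p)\alpha_i+\sum_{p'\in\Sigma,\ p'\ne p}\epsilon_{p'}(y_p)(\alpha_{p'}+\alpha_p)=\gamma(y_p)\alpha_p,
\end{equation}
where $(-1)^{\epsilon_{p'}(y_p)}=\big(\frac p{p'}\big)$. Thus $\Sel_2E^n$, viewed as a set of labelings, is determined by $\gcd(n,2N)$, the classes modulo $8N$ of the primes in $\Sigma$, and the Legendre symbols between these primes.

From now on we assume that $\Sigma$ is nonempty. The four cocycles $\frac12(1-\rho_n)t$ with $t\in E[2]$ lie in $\Sel_2E^n$, and we call them the \emph{torsion classes}. The class attached to $t$ has label $t$ at every $p\in\Sigma$. A tuple of elements of $\Sel_2E^n$ is \emph{independent} if it is linearly independent modulo the torsion classes.

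\begin{lemma}\label{lem:algebra}
The elements of $\gamma(G)$ generate $\End(E[2])$ as a unital $\F_2$-algebra.
\end{lemma}

\begin{proof}
If $\gamma(G)$ preserved the line spanned by $t\bmod2$, then $t\bmod4$ would generate a Galois stable cyclic subgroup of order $4$, contrary to \eqref{eq:hyp}. So the algebra acts irreducibly, and it is either $\F_4$ or everything. The image of complex conjugation is an idempotent of rank one, which rules out $\F_4$.
\end{proof}

\subsection{Lifting cocycles}
Take $\phi=\phi_\alpha\bmod2^k$ in $Z_k(n)$, with $\alpha$ valued in $T$. At each place $v$, choose a Kummer cocycle $\kappa_v$ modulo $2^{k+1}$ lifting the restriction of $\phi$. On $F_v$ we may write
\[
\phi_\alpha\equiv\kappa_v+2^ko_v\bmod2^{k+1}\qquad\text{with}\qquad o_v\in\Hom(F_v,E[2])=H^1(\Q_v,E[2]).
\]
In particular, $\phi_\alpha\bmod2^{k+1}$ factors through $G$ by Lemma \ref{lem:koch}. For $p\nmid2Nn$ we take $o_p=0$. For $\psi\in\Sel_2E^n$, set
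\[
\langle\phi,\psi\rangle=\sum_v(o_v,\psi)_v\in\F_2,
\]
where $(\ ,\ )_v$ is the local Tate pairing. This is the Cassels--Tate pairing. Each term is independent of $\kappa_v$, since the local Kummer image in $H^1(\Q_v,E[2])$ is isotropic. By reciprocity, the sum is independent of the global lift of $\phi$, and hence of the frame.

For $p\in\Sigma$ we may take $\kappa_p=\frac12(1-\rho_n)\alpha_p$. Then $o_p$ is unramified, and
\begin{equation}\label{eq:localterm}
(o_p,\psi)_p=\big(2^{-k}R_p(\alpha)\big)\wedge\psi(x_p),
\end{equation}
where $\wedge$ denotes reduction modulo $2$ followed by the Weil pairing $E[2]\times E[2]\to\F_2$.

\begin{definition}
Let $Z_k^*(n)$ be the set of $\phi\in Z_k(n)$ whose reduction $\bar\phi\in\Sel_2E^n$ is not a torsion class. Put
\[
\Psi_k(n)=\sum_{\phi\in Z_k^*(n)}\ \sum_{\substack{\psi\in\Sel_2E^n\\(\bar\phi,\psi)\text{ independent}}}(-1)^{\langle\phi,\psi\rangle}.
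\]
\end{definition}

\begin{lemma}\label{lem:recursion}
We have $\#Z_{k+1}^*(n)\le8\,\#Z_k^*(n)+\Psi_k(n)$. If $\crk(E^n)\ge2$, then $\#Z_k^*(n)\ge\frac34\cdot16^k$.
\end{lemma}

\begin{proof}
If $\phi\in Z_k(n)$ lifts to $Z_{k+1}(n)$, then $\langle\phi,\cdot\rangle$ vanishes, and the lifts form a coset of $\Sel_2E^n$. In any case the sum $\sum_{\psi\in\Sel_2E^n}(-1)^{\langle\phi,\psi\rangle}$ is nonnegative, so it is an upper bound for the number of lifts. For $\phi\in Z_k^*(n)$, exactly $8$ choices of $\psi$ fail to give an independent pair. This proves the first claim.

For the second, consider the group of cocycles $G\to E^n[2^\infty]$ representing Selmer classes. Its $2^k$-torsion is $Z_k(n)$. The coboundaries form a copy of $(\Q_2/\Z_2)^2$, so the group contains $(\Q_2/\Z_2)^4$ when $\crk(E^n)\ge2$. The map $\phi\mapsto\bar\phi$ sends the resulting subgroup $(\Z/2^k\Z)^4$ onto a group of order $16$, which contains at most $4$ torsion classes.
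\end{proof}

\section{The $2$-Selmer group at shifted primes}\label{sec:two}

\begin{definition}\label{def:good}
A marked integer is \emph{good} if the following hold.
\begin{enumerate}
\item[(1)] We have $\omega(n)\le10\ell$.
\item[(2)] We have $\#\Sel_2E^n\le K$.
\item[(3)] For every independent pair $(\phi,\psi)$ in $\Sel_2E^n$, each element of $E[2]^2$ equals $(\phi(x_{P_i}),\psi(x_{P_i}))$ for at least $K/32$ indices $1\le i\le K$.
\end{enumerate}
This does not depend on the frame.
\end{definition}

\begin{proposition}\label{prop:good}
For large $K$, the number of elements of $\mcP(X,h)$ that are not good is $O(M/\log K)+o(M)$.
\end{proposition}

We will compare $\mcP(X,h)$ with a random model by sieving in the variable $P_0$. As in \cite{KPS,KS26}, which adapt an argument of Erd\H{o}s \cite{Erdos}, we pay a bounded factor to ignore the symbols at the largest primes.

\subsection{A random model}
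Let $X'$ be the power of $2$ in $[X,2X)$. Form a random squarefree integer $m_1$ by including each prime $p\le X'$ not dividing $h$ independently, with probability $1/p$. Independently choose $P_1,\dots,P_K$ among the primes $P\in(Y,Y^2]$ not dividing $h$, with probability proportional to $1/(P-1)$. Put $m=m_1P_1\cdots P_K$.

Finally, adjoin a formal prime $P_0$. Its class in $(\Z/8N\Z)^\times$ and its symbols $\big(\frac{P_0}p\big)$ for $p\in\Sigma(m)$ are chosen uniformly and independently. If $m$ is squarefree, these data determine the labelings in $\Sel_2E^{mP_0}$.

\begin{lemma}\label{lem:model}
With probability at least $1-O(1/K)-o(1)$, the integer $m$ is squarefree and conditions (2) and (3) of Definition \ref{def:good} hold.
\end{lemma}

\begin{proof}
Let $z$ be the least power of $2$ above $\exp(\ell^3)$. Split $\Sigma=\Sigma(m)\cup\{P_0\}$ into the set $\Sigma_0$ of primes up to $z$ and its complement $\Sigma_1$, with $P_0\in\Sigma_1$. Let $\Sigma_2$ be the set of prime factors of $m$ that lie in dyadic intervals $(2^i,2^{i+1}]$ with $2^i\ge\exp\sqrt{\log X}$. With probability $1-o(1)$, the following hold.
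\begin{enumerate}
\item[(a)] We have $\#\Sigma_0\le\sqrt\ell$, $\#\Sigma_1\le2\ell$ and $\#\Sigma_2\ge\ell/3$. No dyadic interval above $z$ contains two prime factors of $m$, counted with multiplicity.
\item[(b)] Every class in $(\Z/8N\Z)^\times$ contains at least $\ell/(16N)$ primes of $\Sigma_1$.
\item[(c)] Every nontrivial quadratic character modulo $8N\prod_{p\in\Sigma_0}p$ takes the value $-1$ on $\Sigma_1$.
\end{enumerate}
For (a) and (b), use Mertens' estimates with the inequalities of Markov and Chebyshev, noting that the primes above $z$ dividing $h$ have reciprocal sum $o(1)$. For (c), fix $\Sigma_0$ with $\#\Sigma_0\le\sqrt\ell$. There are $O(2^{\sqrt\ell})$ characters $\chi$ to consider. The bound $L(1+1/\log X,\chi)\ll\ell^4$ gives $\sum_{p\le X}\chi(p)/p\le O(\log\ell)$. So each $\chi$ is trivial on $\Sigma_1$ with probability at most $\exp(-\ell/2+O(\log\ell))$.

Now condition on the primes of $m$ up to $z$, on the dyadic intervals containing the other primes of $m_1$, and on those containing $P_1,\dots,P_K$. Assume that (a) holds. The primes in $\Sigma_1$ are then independent. Define the \emph{type} of $p\in\Sigma_1$ to be its class modulo $8N$ together with its Legendre symbols modulo the primes in $\Sigma_0$. Conditions (b) and (c) depend only on the types.

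By \cite[Lemma 4]{HB1}, for coefficients of modulus at most $1$ supported on odd squarefree integers,
\[
\sum_{H_1<n_1\le2H_1}\ \sum_{H_2<n_2\le2H_2}a_{n_1}b_{n_2}\Big(\frac{n_1}{n_2}\Big)\ll H_1H_2\min(H_1,H_2)^{-1/32}.
\]
Choose one Legendre symbol for each unordered pair in $\Sigma_1$. Any nonempty product of these symbols, times the indicator of given types, has expectation $O(z^{-1/32}(\log X)^2)$. The expectation is zero if the product involves $P_0$. There are only $\exp(O(\ell^2))$ choices of types and symbols. At a cost of $o(1)$, we may therefore assume that these symbols are uniform, independent, and independent of the types.

Let $j\in\{1,2\}$ and $V=E[2]^j$. A $j$-tuple of Selmer elements is a labeling $\alpha$ with values in $V$ satisfying \eqref{eq:levelone}. We claim that, for any prescribed labels at $P_1,\dots,P_K$, the expected number of independent $j$-tuples with these labels, counted only when (b) and (c) hold, is
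\begin{equation}\label{eq:claim}
O\big((\#V)^{-K}\big)+o(1).
\end{equation}

Given $\alpha$, let $W\subseteq V$ be the span of the elements $\alpha_p+\alpha_{p'}$ with $p,p'\in\Sigma_1$. Choose at most five primes of $\Sigma_1$ whose labels have the same affine span as all the labels on $\Sigma_1$. For each other $p\in\Sigma_1$, the symbols between $p$ and the chosen primes make the left side of \eqref{eq:levelone} uniform on a coset of $W$, independently for different $p$. Hence, given the types,
\begin{equation}\label{eq:probW}
\mathbb{P}\big(\text{\eqref{eq:levelone} holds for all }p\in\Sigma_1\big)\ll(\#W)^{-\#\Sigma_1}.
\end{equation}
There are $O(16^{\sqrt\ell})$ choices for the labels outside $\Sigma_1$. We distinguish three cases.

\paragraph{Case 1: $W\neq V$.} After adding torsion classes, which costs a bounded factor, we may assume that all labels on $\Sigma_1$ lie in $W$. For $p\in\Sigma_1$, equation \eqref{eq:levelone} then implies
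\[
\gamma(y_p)\alpha_p\equiv\sum_{i\in S\cup\Sigma_0}\epsilon_i(y_p)\alpha_i\pmod W.
\]
Suppose that $W$ is not stable under $\gamma(G)$. By (b), there are at least $\ell/(16N)$ primes at which this congruence leaves at most $\#W/2$ choices for $\alpha_p$. By \eqref{eq:probW}, the contribution is $O(16^{\sqrt\ell}2^{-\ell/(16N)})=o(1)$.

Suppose instead that $W$ is stable. By Lemma \ref{lem:algebra}, some nontrivial $\F_2$-linear combination of the $j$ projections $V\to E[2]$ vanishes on $W$. By independence, this gives a nonzero Selmer element whose labels vanish on $\Sigma_1$. By \eqref{eq:levelone}, it vanishes on $y_p$ for all $p\in\Sigma_1$. This contradicts (c).

\paragraph{Case 2: $W=V$, but the labels on $\Sigma_2$ lie in an affine hyperplane.} The labels on $\Sigma_1$ can be chosen in $O(2^{-\ell/3}(\#V)^{\#\Sigma_1})$ ways, so \eqref{eq:probW} again gives a contribution of $o(1)$.

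\paragraph{Case 3: the labels on $\Sigma_2$ affinely span $V$.} Choose at most five primes of $\Sigma_2$ whose labels affinely span $V$. By the Brun--Titchmarsh inequality, the joint distribution of their types is at most a constant times the uniform distribution. Under the uniform distribution, their symbols at $\Sigma_0$ make the left sides of \eqref{eq:levelone} for $p\in\Sigma_0$ independent and uniform on $V$. Together with \eqref{eq:probW}, this shows that $\alpha$ satisfies \eqref{eq:levelone} on all of $\Sigma$ with probability $O((\#V)^{-\#\Sigma})$. There are $O((\#V)^{\#\Sigma-K})$ labelings with the prescribed values. This proves \eqref{eq:claim}.

\medskip
Summing \eqref{eq:claim} with $j=1$ over all prescribed labels and using Markov's inequality, we find that (2) fails with probability $O(1/K)+o(1)$. For $j=2$, Chebyshev's inequality shows that only a proportion $O(1/K)$ of the elements of $V^K$ take some value fewer than $K/32$ times. Summing \eqref{eq:claim} over these gives the same bound for (3).
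\end{proof}

\subsection{Proof of Proposition \ref{prop:good}}
Since $\sum_{n\le X}2^{\omega(n)}\ll X\log X$, condition (1) fails for $o(M)$ marked integers. We also discard the $O_K(\log X)$ elements of $\mcP(X,h)$ with $\gcd(n,h)>1$.

Put $u=\lfloor\frac12\log_2K\rfloor$, which we may assume exceeds $10$. Let $n^\flat$ be the product of the primes up to $X^{1/u}$ dividing $n$. It is divisible by $P_1\cdots P_K\le X^{1/100}$ and not by $P_0$. The Brun--Titchmarsh inequality and \eqref{eq:mertens} give
\[
\sum_{\mcP(X,h)}\log\frac{n^\flat}{P_1\cdots P_K}\ll M\sum_{p\le X^{1/u}}\frac{\log p}{p-1}\ll\frac{M\log X}u.
\]
After discarding $O(M/u)$ elements, we may thus assume that $n^\flat\le X^{1/30}$.

Fix $m=n/P_0\le X^{9/10}$ and $P_1,\dots,P_K$. Put $Q=\mathrm{lcm}(8N,n^\flat)$, which depends only on $m$. Since $X/(mQ)\gg X^{1/15}$, the upper bound sieve for two linear forms \cite[Theorem 2.2]{HR} applies in each reduced class modulo $Q$. It shows that the number of primes $P_0\le X/m$ in such a class with $|mP_0-h|$ prime is
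\[
\ll\frac1{\varphi(Q)}\cdot\frac{|h|}{\varphi(|h|)}\cdot\frac{X}{\varphi(m)(\log X)^2}.
\]
At most $u$ primes of $m$ do not divide $Q$. So the number of such $P_0$ with a given class modulo $8N$ and given symbols at all primes of $\Sigma(m)$ is
\[
\ll2^u\cdot2^{-\#\Sigma(m)}\cdot\frac{|h|}{\varphi(|h|)}\cdot\frac X{\varphi(m)(\log X)^2}.
\]
In the random model, the probability of seeing the same $m,P_1,\dots,P_K$ and the same data for $P_0$ is
\[
\gg\frac{2^{-\#\Sigma(m)}}{(\log2)^K\varphi(m)}\prod_{p\le X',\ p\nmid h}\Big(1-\frac1p\Big)\gg\frac{2^{-\#\Sigma(m)}}{(\log2)^K\varphi(m)}\cdot\frac{|h|}{\varphi(|h|)\log X}.
\]
The ratio of these two bounds is $O(2^uM)$. By Lemma \ref{lem:model}, the number of remaining elements failing (2) or (3) is $O(2^uM/K)+o(M)$. Since $2^u\le\sqrt K$, the proposition follows. \qed

\section{Character sums in progressions}\label{sec:sums}

\begin{definition}
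Partition $(Y,Y^2]$ into intervals of the form $(H,2^{1/K}H]$, which we call \emph{short}. A \emph{grid} consists of a squarefree integer $d$, a prime $P_0\in(X^{1/10},X^{1/5}]$ dividing $d$, and short intervals $I_1,\dots,I_K$ with $d\prod_i\inf I_i\le X$. Its \emph{points} are the marked integers
\[
(dP_1\cdots P_K,P_0,P_1,\dots,P_K)\quad\text{with}\quad P_i\in I_i\text{ for }1\le i\le K.
\]
Let $\mcG$ be the set of good points of all grids.
\end{definition}

Every good marked integer with $n\le X$ lies in $\mcG$, and every element of $\mcG$ has $n\le2X$. In this section, $\delta$ denotes a positive constant depending on $K$, whose value may change from line to line.

\begin{proposition}\label{prop:sums}
Let $1\le k\le K/32-1$. For all integers $1\le e\le Y^{1/4}$ and $c$, we have
\[
\sum_{\mcG,\ n\equiv c\bmod e}\Psi_k(n)\ll_K\frac Xe\exp\big(-\delta\sqrt{\log X}\big).
\]
\end{proposition}

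\subsection{Governing fields}
For $g\in F$, let $\partial_ig\in\Z_2[[F]]$ be the Fox derivative of $g$ with respect to $x_i$, viewed as a $\Z_2$-valued measure on $F$. A continuous cocycle $\phi$ on $F$ that vanishes on almost all generators is given by
\begin{equation}\label{eq:fox}
\phi(g)=\sum_i\int_F\sigma\,\phi(x_i)\ d(\partial_ig)(\sigma).
\end{equation}
For a finite set $J$ of odd primes and an odd prime $p$, define the Milnor invariant
\[
\theta_{J,p}(g)=\int_F\ \prod_{p'\in J}\epsilon_{p'}\ d(\partial_pg)\ \bmod2.
\]

Let $C$ be the elementary abelian $2$-group with basis $\sigma_1,\dots,\sigma_k$, and put $\Gamma=\F_2[C]\rtimes C$. The elements $t_J=\prod_{j\in J}(1+\sigma_j)$ with $J\subseteq[k]=\{1,\dots,k\}$ form a basis of $\F_2[C]$. The center of $\Gamma$ has order $2$ and is generated by $(t_{[k]},1)$.

\begin{definition}
A \emph{cube} is a tuple $Q=(p_j^0,p_j^1)_{0\le j\le k}$ of $2k+2$ distinct primes in $(Y,Y^2]$. Its \emph{vertices} are the tuples $(p_0^{\omega_0},\dots,p_k^{\omega_k})$ with $\omega\in\{0,1\}^{k+1}$. Define $\Phi_Q:F\to\Gamma$ by sending the generators at $p_0^0,p_0^1$ to $(t_\emptyset,1)$, those at $p_j^0,p_j^1$ to $(0,\sigma_j)$ for $j\ge1$, and all others to the identity. We call $Q$ \emph{admissible} if $\Phi_Q$ factors through $G$.
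\end{definition}

By \eqref{eq:fox}, the coefficient of $t_J$ in $\Phi_Q(g)$ is
\begin{equation}\label{eq:coeff}
\sum_{\omega\in\{0,1\}^{J\cup\{0\}}}\theta_{\{p_j^{\omega_j}\,:\,j\in J\},\,p_0^{\omega_0}}(g).
\end{equation}
We write $\Theta_Q(g)$ for this coefficient when $J=[k]$.

Define the \emph{color} of a tuple of distinct primes $(p_0,\dots,p_k)$ to be the list of values
\[
\epsilon_{p_j}(y_{p_0})\quad\text{and}\quad\theta_{\{p_i\,:\,i\in J\},\,p_0}(y_{p_j})\qquad\text{for }j\in[k]\text{ and }J\subseteq[k]\setminus\{j\}.
\]
There are $O_K(1)$ colors.

\begin{lemma}\label{lem:color}
A cube whose vertices all have the same color is admissible.
\end{lemma}

\begin{proof}
For $p$ in $Q$, the element $\Phi_Q(x_p)$ is an involution. By Lemma \ref{lem:koch}, it suffices to show that it commutes with $\Phi_Q(y_p)$.

For $p\in\{p_0^0,p_0^1\}$, we need $\Phi_Q(y_p)$ to have trivial image in $C$. This holds because $\epsilon_{p_j^0}(y_p)=\epsilon_{p_j^1}(y_p)$ for each $j\ge1$. For $p\in\{p_j^0,p_j^1\}$ with $j\ge1$, we need the coefficient of $t_J$ in $\Phi_Q(y_p)$ to vanish whenever $j\notin J$. By \eqref{eq:coeff}, this coefficient is a sum of an even number of equal terms.
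\end{proof}

We will use the following form of \cite[Theorem 1.9]{LOS}.

\begin{theorem}[Lemke Oliver--Smith]\label{thm:LOS}
Fix an integer $D\ge2$ and $0<\eta<1$. There is $c_0>0$ such that the following holds for all large $\Delta$. With at most $\Delta^{2\eta}$ exceptions, every Galois extension $L/\Q$ of degree $D$ and absolute discriminant at most $\Delta$ satisfies
\[
\Big|\sum_{p\le H,\ p\text{ unramified}}\chi(\Frob\,p)\Big|\le\frac H{\log H}\exp\big(-c_0\sqrt{\log H}\big)
\]
for all faithful irreducible characters $\chi$ of $\mathrm{Gal}(L/\Q)$ and all $H\ge(\log\Delta)^{2+D/(2\eta)}$.
\end{theorem}

\begin{lemma}\label{lem:frame}
For large $Y$, there is a frame such that all but at most $Y^{1/2}$ admissible cubes $Q$ satisfy
\[
\sum_{b\le H,\ b\text{ prime}}(-1)^{\Theta_Q(y_b)}\ll_KH\exp\big(-\delta\sqrt{\log Y}\big)\quad\text{for all }Y\le H\le Y^2.
\]
\end{lemma}

\begin{proof}
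Let $\xi$ be the class function on $\Gamma$ obtained by averaging the sign $(-1)^{\text{coefficient of }t_{[k]}}$ over conjugacy classes. Multiplication by the central involution changes the sign of $\xi$. So $\xi$ is a combination of irreducible characters whose kernels do not contain the center. These characters are faithful, because every nontrivial normal subgroup of a $2$-group meets the center.

Start with any frame. For each odd prime $p\le Y^2$, move the chosen place above $p$ by an independent Haar random Galois element. Whether $Q$ is admissible, and the homomorphism $G\to\Gamma$ that it then defines, depend only on the choices at the primes in $Q$. Indeed, the condition of killing any other $x_p$ is invariant under conjugation. Given those choices, the signs $(-1)^{\Theta_Q(y_b)}$ for odd $b\le Y^2$ outside $Q$ are independent, with means $\xi(\Frob\,b)$. There are $Y^{O_K(1)}$ pairs consisting of a cube and an integer $H\le Y^2$. By Hoeffding's inequality, we can therefore fix a frame in which
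\[
\sum_{b\le H}(-1)^{\Theta_Q(y_b)}=\sum_{b\le H,\ b\text{ not in }Q}\xi(\Frob\,b)+O_K\big(\sqrt H\log Y\big)
\]
for all admissible $Q$ and all $Y\le H\le Y^2$.

An admissible cube defines a $\Gamma$-extension of $\Q$. It is tamely ramified at the primes in $Q$ and unramified at all other primes. So its discriminant is at most $\Delta=Y^{4(k+1)\#\Gamma}$, and each field arises from $O_K(1)$ cubes. Now apply Theorem \ref{thm:LOS}, with $\eta$ chosen so that $\Delta^{2\eta}=Y^{1/3}$.
\end{proof}

We use this frame for the rest of the proof of Proposition \ref{prop:sums}.

\subsection{A multilinear estimate}
Consider $k+3$ variables $p_0,\dots,p_k,b,t$, grouped into the $k+2$ \emph{blocks}
\[
\{p_0\},\ \{p_1\},\ \dots,\ \{p_k\},\ \{b,t\}.
\]
Call a function of these variables \emph{simple} if it is a product of functions of modulus at most $1$, each of which is independent of some block. The role of $t$ is to absorb the congruence condition, so that $b$ can range over all primes in an interval.

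\begin{lemma}\label{lem:multi}
Let $I_0,\dots,I_k,I_b,I_t$ be short intervals, and let $B$ be the product of their lengths. Let $e\le Y^{1/4}$, let $c$ be coprime to $e$, and let $U$ be simple. Then
\[
\sum_{p_0\cdots p_kbt\equiv c\bmod e}U(p_0,\dots,p_k,b,t)\,(-1)^{\theta_{\{p_1,\dots,p_k\},p_0}(y_b)}\ll_K\frac Be\exp\big(-\delta\sqrt{\log Y}\big),
\]
where the variables run over distinct primes in their respective intervals.
\end{lemma}

\begin{proof}
Fix the color of $\mathbf p=(p_0,\dots,p_k)$, and fix a reduced class modulo $e$ for each $p_j$. Let $A_j$ be the set of all integers of $I_j$ in that class, so that $\#A_j\gg_KY^{3/4}$. The congruence becomes $bt\equiv c'\bmod e$ for some reduced class $c'$. Let $\Omega$ be the set of its solutions with $b\in I_b$ prime and $t\in I_t$ any integer. The sum of $\#\Omega\prod_j\#A_j$ over all choices of classes is $O_K(B/e)$. So it suffices to show that the summand, extended by zero, has average $O_K(\exp(-\delta\sqrt{\log Y}))$ on $\prod_jA_j\times\Omega$.

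The conditions that the variables be prime and distinct involve at most two variables each, and there are at least three blocks. We may thus write the summand as $fU_0\cdots U_k$, where $|U_j|\le1$, where $U_j$ is independent of $p_j$, and where
\[
f(\mathbf p,b)=U'(\mathbf p)\,(-1)^{\theta_{\{p_1,\dots,p_k\},p_0}(y_b)}.
\]
Here $|U'|\le1$, and $U'$ is supported on tuples of distinct primes of the fixed color. Applying the Cauchy--Schwarz inequality once for each $p_j$ removes the functions $U_j$, as in \cite{BNS}. This gives
\[
\big|\Avg fU_0\cdots U_k\big|^{2^{k+1}}\le\Avg_{p_j^0,p_j^1\in A_j}\Big|\Avg_{(b,t)\in\Omega}\ \prod_{\omega\in\{0,1\}^{k+1}}\mathcal C^{|\omega|}f(p_0^{\omega_0},\dots,p_k^{\omega_k},b)\Big|,
\]
where $\mathcal C$ is complex conjugation and $|\omega|=\sum_j\omega_j$.

The tuples $(p_j^0,p_j^1)_j$ with a repeated entry contribute $O_K(Y^{-3/4})$. By Lemma \ref{lem:color}, any other tuple with a nonzero contribution is an admissible cube $Q$. By \eqref{eq:coeff}, its term is at most $|\Avg_\Omega(-1)^{\Theta_Q(y_b)}|$. The exceptional cubes of Lemma \ref{lem:frame} form a proportion $O_K(Y^{-1})$ of all tuples.

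For the remaining cubes, note that every prime $b\in I_b$ occurs in $\Omega$ with $|I_t|/e+O(1)$ values of $t$. So, up to $O_K(Y^{-3/4})$, the average over $\Omega$ is the average over all primes in $I_b$. This is $O_K(\exp(-\delta\sqrt{\log Y}))$ by Lemma \ref{lem:frame} and the prime number theorem.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sums}}
Put $e_0=\gcd(c,e)$. The primes $P_1,\dots,P_K$ exceed $e$. So a grid contributes only if $\gcd(d,e)=e_0$, and then the congruence confines $P_1\cdots P_K$ to one reduced class modulo $e/e_0$. The sum of $\prod_i|I_i|$ over the grids with $e_0\mid d$ is $O_K(X(\log X)^K/e_0)$. It therefore suffices to bound the contribution of each grid by
\begin{equation}\label{eq:target}
O_K\Big(\frac{e_0}e\prod_i|I_i|\cdot\exp\big(-\delta\sqrt{\log X}\big)\Big).
\end{equation}
In doing so, we can afford to split the sum into $(\log X)^{O_K(1)}$ pieces. We may assume that $\omega(d)\le10\ell$.

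\paragraph{Fixing the labels.} Fix the classes of $P_1,\dots,P_K$ modulo $8N$, their Legendre symbols modulo each other, and their symbols modulo the primes in $\Sigma(d)$. There are $(\log X)^{O_K(1)}$ choices, and each is cut out by conditions on at most two of the $P_i$ at a time. A choice determines $n_0$, the class of $n$ in $\Q_v^\times/\Q_v^{\times2}$ for each $v\mid2N\infty$, and the labelings in $\Sel_2E^n$. Here and below, the label at $P_i$ is attached to the index $i$. So the choice also determines whether the point is good, and we assume that it is.

Next, fix the labeling $\beta$ of $\psi$. Also fix the labeling $\alpha$ of $\phi$, with entries in a set of representatives in $T$ for $T/2^kT$. We assume that $\alpha\bmod2$ and $\beta$ form an independent pair in $\Sel_2E^n$. There are again $(\log X)^{O_K(1)}$ choices. It remains to sum
\begin{equation}\label{eq:summand}
\mathbf 1\big[\phi_\alpha\bmod2^k\in Z_k(n)\big]\cdot(-1)^{\langle\phi_\alpha,\psi\rangle}.
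\end{equation}

Let $\tau_1,\tau_2$ be a basis of $E[2]$. By condition (3) of Definition \ref{def:good} and the bound $k+1\le K/32$, we can rename $k+3$ of the variables $P_1,\dots,P_K$ so that the labels $(\alpha\bmod2,\beta)$ are
\begin{equation}\label{eq:roles}
(\tau_1,0)\text{ at }p_0,\qquad(0,\tau_2)\text{ at }b,\qquad(0,0)\text{ at }p_1,\dots,p_k\text{ and }t.
\end{equation}
Fix the values of the other $P_i$. Let $\mathcal V$ be the set of these $k+3$ variables. Any function of at most $k+1$ of them is independent of some block.

\paragraph{Expanding the cocycle.} We may write $\rho_n=\rho'\prod_{p\in\mathcal V}(1-2\epsilon_p)$, where $\rho'\equiv1\bmod2$ is independent of the variables. Put $\epsilon_J=\prod_{p\in J}\epsilon_p$. Expanding the product and using \eqref{eq:fox}, we obtain
\begin{align}
\phi_\alpha(g)&=\sum_{J\subseteq\mathcal V}\ \sum_{i\in S\cup\Sigma}(-2)^{\#J}\int_F\epsilon_J\,\rho'\alpha_i\ d(\partial_ig),\label{eq:exp1}\\
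\tfrac12\big(1-\rho_n(y_p)\big)\alpha_p&=\tfrac12\big(1-\rho'(y_p)\big)\alpha_p+\sum_{\emptyset\ne J\subseteq\mathcal V}(-2)^{\#J-1}\epsilon_J(y_p)\,\rho'(y_p)\alpha_p.\label{eq:exp2}
\end{align}
A term of \eqref{eq:exp1} depends only on the variables in $J$, on $i$ if $i$ is a variable, and on $g$. We draw three consequences.
\begin{enumerate}
\item[(i)] For fixed $g$, the value $\phi_\alpha(g)\bmod2^{k+1}$ is a sum of functions of at most $k+1$ variables each.
\item[(ii)] For $p\in\Sigma$, the same is true of $R_p(\alpha)\bmod2^k$.
\item[(iii)] For $p\in\Sigma$, the only terms of $R_p(\alpha)\bmod2^{k+1}$ that involve more than $k+1$ variables have $p\in\mathcal V$. They are
\[
2^k\theta_{J,p'}(y_p)\,\alpha_{p'}\quad\text{with }\#J=k,\qquad\text{and}\qquad2^k\epsilon_J(y_p)\,\alpha_p\quad\text{with }\#J=k+1,
\]
where $J$, $\{p\}$ and, in the first case, $\{p'\}$ are disjoint subsets of $\mathcal V$.
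\end{enumerate}

By Lemma \ref{lem:local}, the summand \eqref{eq:summand} is a product of local factors. For $v\mid2N\infty$, the restriction of $\psi$ to $G_v$ is fixed. So the factor at $v$ is a bounded function of the values of $\phi_\alpha\bmod2^{k+1}$ on the generators of $F_v$. By Fourier expansion and (i), the product of these factors is a linear combination of simple functions, with coefficients of total size $O_K(1)$.

For $p\in\Sigma$, orthogonality of characters and (ii) show that the indicator of $R_p(\alpha)\equiv0\bmod2^k$ is an average of simple functions. Choose a $\Z_2$-linear map $\lambda_p:T\to\Z_2$ lifting $(\cdot)\wedge\beta_p$. On the support of this indicator, \eqref{eq:localterm} gives
\[
(-1)^{(o_p,\psi)_p}=\exp\big(2\pi\sqrt{-1}\,\lambda_p(R_p(\alpha))/2^{k+1}\big).
\]
By (iii), the product of the right sides over $p\in\Sigma$ is a simple function times the product of the signs
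\[
(-1)^{\theta_{J,p'}(y_p)\,(\alpha_{p'}\wedge\beta_p)}\qquad\text{and}\qquad(-1)^{\epsilon_J(y_p)\,(\alpha_p\wedge\beta_p)}.
\]
By \eqref{eq:roles}, the signs of the second kind are trivial, and those of the first kind are trivial unless $p=b$ and $p'=p_0$. In that case, the sign is independent of some block unless $J=\{p_1,\dots,p_k\}$.

Thus \eqref{eq:summand} equals $(-1)^{\theta_{\{p_1,\dots,p_k\},p_0}(y_b)}$ times a linear combination of simple functions, with coefficients of total size $O_K(1)$. The conditions imposed on classes and symbols are simple, as is the condition that $n$ be squarefree. Applying Lemma \ref{lem:multi} with modulus $e/e_0$ and summing over the other $P_i$ gives \eqref{eq:target}. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Put $y=Y^{1/8}$. Let $\nu(x)=\big(\sum_{d\mid x,\ d\le y}\lambda_d\big)^2$ be the Selberg weight \cite[Chapter 3]{HR}. The coefficients are supported on squarefree integers and satisfy
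\[
\lambda_1=1,\qquad|\lambda_d|\le1,\qquad\sum_{d_1,d_2}\frac{\lambda_{d_1}\lambda_{d_2}}{[d_1,d_2]}\le\frac1{\log y}.
\]
The product $P_0\cdots P_K$ has no prime factor up to $y$. Summing $\nu(n-h)$ over all its multiples $n\le2X$ and using \eqref{eq:mertens}, we get
\[
\sum_{\mcG}\nu(n-h)\ll(\log2)^K\frac X{\log y}\ll KM.
\]

Define
\[
B_k=\sum_{\mcG}\nu(n-h)\,\#Z_k^*(n).
\]
Condition (2) of Definition \ref{def:good} gives $B_1\ll K^2M$. Expanding the square writes $\nu(n-h)$ as a combination of the indicators of $n\equiv h\bmod e$ for $e\le Y^{1/4}$, with coefficients bounded by $3^{\omega(e)}$. Since $\nu\ge0$, Lemma \ref{lem:recursion} and Proposition \ref{prop:sums} give
\[
B_{k+1}\le8B_k+o(M)\qquad\text{for }1\le k\le K/32-1.
\]
So, for $k=\lfloor K/32\rfloor$ and large $X$, we have $B_k\ll8^kK^2M$.

The weight $\nu(n-h)$ equals $1$ on all but $O_K(y)$ elements of $\mcP(X,h)$. By the second part of Lemma \ref{lem:recursion}, the number of good elements of $\mcP(X,h)$ with $\crk(E^n)\ge2$ is at most
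\[
\tfrac43\cdot16^{-k}B_k+O_K(y)\ll K^22^{-K/32}M.
\]
The elements that are not good are handled by Proposition \ref{prop:good}. \qed

\section{Applications}\label{sec:apps}

\begin{proof}[Proof of Theorems \ref{thm:shift} and \ref{thm:several}]
The first theorem is the case $s=1$ of the second. Take $q=16(N_1\cdots N_s)^2$, and let $a$ be the integer $n$ in the statement. Every positive squarefree integer congruent to $a$ modulo $q$ has the same class as $a$ in $\Q_v^\times/\Q_v^{\times2}$ for all $v\mid q\infty$. These classes determine the root number of the twist of each $E_i$.

By Lemma \ref{lem:lower}, there are $\gg_qM$ elements of $\mcP(X,h)$ in this progression. Apply Theorem \ref{thm:main} to each $E_i$, and fix $K$ so large that at least half of these elements give corank at most $1$ for every $i$. For those elements, \eqref{eq:parity} determines the coranks. An integer up to $X$ can be marked in only $O_K(1)$ ways, so we obtain $\gg_{K,q}X/\log X$ distinct integers. All but at most $|h|$ of them have the form $p+h$ with $p\le X+|h|$.
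\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:goldbach}]
The curve satisfies \eqref{eq:hyp}. For squarefree $n>0$, the root number of $E^n$ is $1$ if $n\equiv1,2,3\bmod8$, and it is $-1$ otherwise. Take $X=h$ and $q=8$, and choose $a\in\{1+4r,\,2+4r\}$ so that $a-h$ is odd. The preceding argument gives $\gg h/\log h$ squarefree integers $n\le h$ with $h-n$ prime and $\crk(E^n)=r$. If $r=0$, then $E^n(\Q)$ is finite, so $n$ is not a congruent number.
\end{proof}

\end{document}
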